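\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amssymb}
\title{{\bf Logarithmic intertwining operators and the boundedness of
genera of vertex operator algebras}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{rema}{Remark}[section]
\newtheorem{propo}[rema]{Proposition}
\newtheorem{theo}[rema]{Theorem}
\newtheorem{defi}[rema]{Definition}
\newtheorem{lemma}[rema]{Lemma}
\newtheorem{corol}[rema]{Corollary}
\newtheorem{nota}[rema]{Notation}
\numberwithin{equation}{section}
\newcommand{\pf}{{\it Proof}\hspace{2ex}}
\newcommand{\epf}{\hspace{2em}$\square$}
\newcommand{\epfv}{\hspace{1em}$\square$\vspace{1em}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
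\newcommand{\cV}{\mathcal{V}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\wt}{wt}

\begin{document}
\maketitle

\begin{abstract}
The genus of a vertex operator algebra consists of its central charge
and its modular tensor category of modules.  H\"ohn conjectured that a
genus contains only finitely many vertex operator algebras.  We prove
this up to deformation, without assuming semisimplicity: the strongly
finite vertex operator algebras in a genus have finitely many
characters and lie in finitely many algebraic families.  We also prove
that a holomorphic vertex operator algebra of central charge $c$ is
strongly generated in weights at most $3c/8$ and is determined by its
products in these weights.
\end{abstract}

\vspace{2em}

Logarithmic tensor category theory attaches a braided tensor category
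to a suitable vertex operator algebra.  In this paper we ask how far
this category, together with the central charge, determines the
algebra.  The model is the classical theorem that there are only
finitely many positive definite even lattices of a given rank and
discriminant.  Our tools are the logarithmic intertwining operators
studied in \cite{HLZ2} and their correlation functions in genus zero
and genus one.  In Section 1 we state the results and relate them to
earlier work.  In Section 2 we bound the orders of vanishing of
four-point functions.  In Section 3 we evaluate genus-one two-point
functions at the half-periods and show that, modulo Virasoro
descendants, every vector of weight $h$ is a sum of products of two
vectors of total weight at most $2h/3$ plus a constant.  In Section 4
we deduce that a genus admits only finitely many characters.  In
Section 5 we show that finitely many structure constants determine all
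the others, and we construct the families.

\section{Strongly finite vertex operator algebras, their genera and
the main results}

In this section we recall the theory that we need, state the main
results and fix notation.

\begin{defi}{\rm
A vertex operator algebra $V$ is {\em strongly finite} if
$V=\coprod_{n\ge0}V_{(n)}$ with $V_{(0)}=\C\one$, if $V$ is isomorphic
to its contragredient $V'$, and if
$C_2(V)={\rm span}\{u_{-2}v\mid u,v\in V\}$ has finite codimension.
Then $V$ is simple and has a unique invariant form with
$(\one,\one)=1$.  A {\em module} is a grading-restricted generalized
module $W=\coprod_hW_{[h]}$, and its {\em character} is
$\sum_h(\dim W_{[h]})q^{h-c/24}$, where $c$ is the central charge.  We
call $V$ {\em strongly rational} if in addition all modules are
semisimple, and {\em holomorphic} if moreover $V$ is the only simple
module.}
\end{defi}

Intertwining operators are always allowed to be logarithmic.

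\begin{theo}\label{known}
Let $V$ be strongly finite.

(a) (\cite{H2}, \cite{HLZ}, \cite[Theorem 4.5]{Mc}) The $V$-modules
form a modular tensor category, that is, a finite ribbon category with
nondegenerate braiding, not necessarily semisimple.  The duals are the
contragredients and the twist is $e^{2\pi iL(0)}$.  There is an
intertwining operator $\Y$ of type
$\binom{W_1\boxtimes W_2}{W_1\,W_2}$ such that every intertwining
operator of type $\binom{W_3}{W_1\,W_2}$ equals $\Y_f=f\circ\Y$ for a
unique $f\in\Hom(W_1\boxtimes W_2,W_3)$.

(b) (\cite{Mi}) The central charge and the weights of all modules are
rational.
\end{theo}

\begin{defi}{\rm
Let $\cC$ be a modular tensor category and $c\in\Q$.  The {\em genus}
$(\cC,c)$ consists of the strongly finite vertex operator algebras of
central charge $c$ whose module category is ribbon equivalent to
$\cC$.  A {\em family} is a vertex operator algebra over the coordinate
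ring of a smooth connected complex affine variety, with finitely
generated projective weight spaces, all of whose fibers are strongly
finite.}
\end{defi}

\begin{theo}\label{main}
Let $V$ range over a genus $(\cC,c)$.  Then:

(a) Only finitely many series occur as characters of simple
$V$-modules.

(b) There are finitely many families such that every $V$ is isomorphic
to a fiber of one of them.

(c) The dimension of $V/C_2(V)$ is bounded.
\end{theo}

There are only finitely many semisimple modular tensor categories with
a given number of simple objects \cite{BNRW}.  Hence:

\begin{corol}
The conclusions of Theorem \ref{main} hold for the strongly rational
vertex operator algebras with a given central charge and a given number
of simple modules.  \epf
\end{corol}

In the holomorphic case we obtain an explicit bound.

\begin{theo}\label{holo}
Let $V$ be holomorphic of central charge $c>0$.

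(a) $V$ is strongly generated by its vectors of weight at most $3c/8$.

(b) $V$ is determined up to isomorphism by the graded space
$\coprod_{n\le3c/8}V_{(n)}$, the conformal vector, and the products
$u_kv$ for which $u$, $v$ and $u_kv$ all have weight at most $3c/8$.
\end{theo}

Here $c$ is a multiple of $8$.  The constant $3/8$ in (a) cannot be
lowered below $1/8$, since the vertex operator algebra of the lattice
$D_c^+$ needs a generator of weight $c/8$.

\begin{rema}{\rm
Genera were introduced by H\"ohn \cite{Ho} in the semisimple case, and
he conjectured that each genus is finite.  The evidence has come from
classifications in small central charge, such as those of the
holomorphic algebras with $c\le16$ \cite{DM2} and of the nonzero
weight-one Lie algebras for $c=24$ \cite{S}, \cite{EMS}.  It is well
known that each individual strongly finite algebra is strongly finitely
generated (see \cite{KL}).  The point of Theorems \ref{main} and
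\ref{holo} is that the bounds depend only on the genus.}
\end{rema}

\begin{rema}{\rm
We do not prove that the families in Theorem \ref{main}(b) are
constant, and so we do not prove H\"ohn's conjecture in full.  We
reduce it to a statement about first-order deformations of one algebra
at a time; see Corollary \ref{rigid}.}
\end{rema}

\begin{nota}\label{not}{\rm
Fix a genus $(\cC,c)$.  For $V$ in the genus we choose a ribbon
equivalence and regard the objects of $\cC$ as $V$-modules.  Let $G$ be
the direct sum of the indecomposable projective objects, one from each
isomorphism class, and put
\[
r=\dim\Hom(G\boxtimes G\boxtimes G,G),\qquad
\delta=\frac{r-1}2,\qquad\kappa=\frac c8+2\delta,\qquad
N_0=3(\kappa+\delta).
\]
For a holomorphic genus, $G=V$, $r=1$ and $N_0=3c/8$.  Since the twist
is fixed, there is an integer $e>0$, depending only on the genus, such
that $c/24$ and all weights lie in $\frac1e\Z$.  We write $\pi_h$ for
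the projection onto weight $h$, and $W_{[\le h]}=\coprod_{a\le h}W_{[a]}$.}
\end{nota}

In a finite tensor category, duals of projective objects and their
tensor products with arbitrary objects are projective
\cite{EGNO}.  So $G\cong G'$, and every simple object is both a
quotient and a subobject of $G$.  It follows that
\begin{equation}\label{r}
\dim\Hom(W_1\boxtimes W_2\boxtimes W_3,W_4)\le r
\quad\mbox{if each $W_i$ is simple or equal to $G$.}
\end{equation}
In particular $G\boxtimes G$ is a direct summand of $G^{\oplus r}$, and
$\dim\End G\le r$.  The nilpotent part of $L(0)$ is a module map, so
the Jordan blocks of $L(0)$ have size at most $r$.  By
\cite[Proposition 3.20]{HLZ2}, intertwining operators have degree at
most $3r-3$ in $\log x$.

We shall use three further facts from \cite[Propositions 3.36, 3.44 and
3.46]{HLZ2}.  Let $\Y_1$ be an intertwining operator of type
$\binom{W_3}{W_1\,W_2}$.  First,
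\begin{equation}\label{conj}
y^{L(0)}\Y_1(w,x)y^{-L(0)}=\Y_1(y^{L(0)}w,xy),
\end{equation}
so that $\Y_1$ is recovered from its value at $x=1$, $\log x=0$ and the
action of $L(0)$.  Next, there are intertwining operators $\Y_2$ of type
$\binom{W_3}{W_2\,W_1}$ and $\Y_3$ of type $\binom{W_2'}{W_1\,W_3'}$,
depending linearly on $\Y_1$, such that
\begin{align}
\langle w_3',\Y_1(w_1,1)w_2\rangle
&=\langle e^{\pi iL(0)}e^{L(1)}w_3',
\Y_2(e^{-\pi iL(0)}w_2,1)e^{-\pi iL(0)}w_1\rangle,\label{sym1}\\
\langle w_3',\Y_1(w_1,1)w_2\rangle
&=\langle\Y_3(e^{L(1)}e^{\pi iL(0)}w_1,1)w_3',w_2\rangle.\label{sym2}
\end{align}
Thus the three vectors can be permuted at the cost of applying
polynomials in $L(0)$ and $L(1)$, which do not raise weights.  Applying
these symmetries to the vertex operator of $W'$ gives an intertwining
operator $\Y_{\rm ev}$ of type $\binom V{W'\,W}$ with
\begin{equation}\label{ev}
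(\one,\Y_{\rm ev}(w',1)w)
=\langle e^{L(-1)}e^{L(1)}e^{\pi iL(0)}w',w\rangle.
\end{equation}
Every linear functional on $W_{[h]}$ has the form (\ref{ev}) for some
$w'\in W'_{[\le h]}$.

\section{Wronskians and orders of vanishing of four-point functions}

In this section we prove an inequality for the intermediate weights in
a four-point function.  It gives a lower bound for weights and a lower
bound for the growth of $G$.

A multivalued holomorphic function on a punctured disc with coordinate
$t$ is {\em regular} at $t=0$ if it is a finite sum of terms
$t^a(\log t)^lg(t)$, with $a$ real and $g$ holomorphic.  Its {\em order}
is the least exponent of $t$ in its expansion.  The following use of
Wronskians is classical; in conformal field theory see \cite{MMS}.

\begin{lemma}\label{wr}
Let $X$ be a compact Riemann surface of genus $g$ and $D\subset X$ a
finite set with $2g-2+|D|>0$.  Let $\cE$ be a nonzero space of
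multivalued holomorphic functions on $X\setminus D$, of dimension at
most $\rho$, closed under analytic continuation.  Suppose that at each
$p\in D$ all elements of $\cE$ are regular of order at least $e_p$, and
that at one point $p$ some nonzero element has order at least $e_p+A$,
where $A\ge0$.  Then
\[
\sum_{p\in D}e_p+\frac A\rho\le\frac{\rho-1}2\,(2g-2+|D|).
\]
\end{lemma}
\pf We may assume $\dim\cE=\rho$.  The Wronskian of a basis is a nonzero
$\rho(\rho-1)/2$-differential, which is multiplied by scalars under
monodromy.  Divide it by a power of a meromorphic $1$-form and apply the
residue theorem to the logarithmic derivative of the quotient.  This
shows that its orders add up to $\rho(\rho-1)(g-1)$.  The order is
nonnegative outside $D$.  At $p\in D$ it is at least the sum of the
orders of the members of any basis, minus $\rho(\rho-1)/2$.  Adding
these bounds gives the inequality.  \epfv

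Let $w_1,w_2,w_3\in G$ and $w_4'\in G'$ be homogeneous, of weights
$h_1,\dots,h_4$.  For $f\in H=\Hom(G\boxtimes(G\boxtimes G),G)$ put
\begin{equation}\label{s}
\Phi_f(x)=\langle w_4',f\,\Y(w_1,1)\Y(w_2,x)w_3\rangle.
\end{equation}
By the convergence, associativity and commutativity of intertwining
operators (\cite{HLZ}, \cite{H2}), this series converges for $0<|x|<1$
and extends to a multivalued function on $\C\setminus\{0,1\}$, regular
at $0$, $1$ and $\infty$.  Near $1$ and $\infty$ it has the expansions
\begin{equation}\label{tu}
\langle w_4',f'\,\Y(\Y(w_1,1-x)w_2,x)w_3\rangle,\qquad
\langle w_4',f''\,\Y(w_2,x)\Y(w_1,1)w_3\rangle,
\end{equation}
where $f'$ and $f''$ are obtained from $f$ by associativity and braiding
isomorphisms.  The monodromy of the $H^*$-valued function
$\Phi:f\mapsto\Phi_f$ is given by double braidings.  Thus $\Phi$ lies in
the space $\mathfrak F$ of all $H^*$-valued multivalued functions that
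have this monodromy and are regular at $0,1,\infty$.  This space depends
only on $\cC$.

In each of the three expansions the inner operator produces a vector of
$G\boxtimes G$, whose weight we call the {\em intermediate weight}.  The
terms with intermediate weights $s$, $t$ and $u$ have orders at least
\begin{equation}\label{orders}
s-h_2-h_3,\qquad t-h_1-h_2,\qquad u+h_2-h_4
\end{equation}
at $0$, $1$ and $\infty$, respectively.  Lemma \ref{wr}, applied to the
span of the components of an element of $\mathfrak F$, gives:

\begin{propo}\label{four}
If a nonzero element of $\mathfrak F$ has orders at least
(\ref{orders}), then
\[
s+t+u\le h_1+h_2+h_3+h_4+\delta.\qquad\square
\]
\end{propo}

\begin{corol}\label{square}
All weights of all modules are at least $-\delta$.  For every $h$,
\[
(\dim G_{[h]})^2\le3r^2\dim G_{[\le4h+3\delta]}.
\]
\end{corol}
\pf Let $\xi=\sum a_i\otimes b_i$ be a nonzero element of
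$G_{[h]}\otimes G_{[h]}$, and insert it in (\ref{s}) in place of
$w_2\otimes w_3$.  Identify $G$ with $G'$ and choose $f$ so that the
expansion at $1$ is
\[
\sum_i\langle w_4',Y_G(\Y_{\rm ev}(w_1,1-x)a_i,x)b_i\rangle.
\]
The lowest power of $1-x$ comes from $V_{(0)}$ alone.  By (\ref{ev}) its
coefficient is nonzero for some homogeneous $w_1$ and $w_4'$ with
$h_1\le h$ and $h_4=h$.  So $\Phi\ne0$, and the least intermediate
weights satisfy $s+t+u\le4h+\delta$.

If $h$ is the least weight of $G$, and hence of any module, this gives
$3h\le4h+\delta$, the first assertion.  For general $h$ we now get
$s\le4h+3\delta$.  Hence the map sending $\xi$ to the coefficients of
$\sum_i\Y(a_i,x)b_i$ of weight at most $4h+3\delta$ is injective.  In
each weight there are fewer than $3r$ powers of $\log x$, and
$G\boxtimes G$ embeds in $G^{\oplus r}$.  \epf

\begin{rema}{\rm
For a simple vertex operator algebra, the injectivity of
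$u\otimes v\mapsto Y(u,x)v$ goes back to \cite{DM1}.  The second part of
Corollary \ref{square} is a quantitative form of this for modules.}
\end{rema}

\section{Genus-one two-point functions and a spanning theorem for
modules}

In this section we prove the result on which the rest of the paper
depends.

\begin{theo}\label{span}
For every module $W$ and every $h$, the space $W_{[h]}$ is spanned by
$L(-1)W_{[h-1]}$, $L(-2)W_{[h-2]}$ and the vectors
$\pi_h\Y_f(a,1)b$, where $f\in\Hom(G\boxtimes G,W)$ and $a,b\in G$ are
homogeneous with
\begin{equation}\label{light}
\wt a+\wt b\le\frac{2h}3+\kappa.
\end{equation}
\end{theo}

We first recall pseudo-traces \cite{Mi}, \cite{F}.  Let $\Lambda$ be a
finite-dimensional algebra with a symmetric linear functional $\phi$.
Let $M$ be a $V$-module with a commuting right action of $\Lambda$,
projective over $\Lambda$.  We write $\Tr^\phi$ for the
Hattori--Stallings trace composed with $\phi$, summed over the weight
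spaces.  Put $q=e^{2\pi i\tau}$ and $q_z=e^{2\pi iz}$, and let
\[
\cU(x)=(2\pi ix)^{L(0)}\exp\Big(-\sum_{n>0}A_nL(n)\Big)
\]
be the operator of \cite{H3} implementing the change of coordinate
$z\mapsto x(q_z-1)$.  The values of the constants $A_n$ will not matter.
For a module $X$, let $\cT(X)$ be the span of the maps
\begin{equation}\label{one}
w\mapsto S(w;\tau)=\Tr^\phi_M\Y_g(\cU(1)w,1)q^{L(0)-c/24}
\qquad(w\in X),
\end{equation}
for all $\Lambda$, $\phi$, $M$ and all $\Lambda$-linear module maps
$g:X\boxtimes M\to M$.

\begin{theo}[\cite{F}, \cite{H3}]\label{modinv}
(a) The series (\ref{one}) converge on the upper half plane.  If
$S\in\cT(X)$ and $\gamma\in SL_2(\Z)$ has automorphy factor
$j=j(\gamma,\tau)$, then $w\mapsto S(j^{-L(0)}w;\gamma\tau)$ lies in
$\cT(X)$.

(b) Let $\widetilde M$ be another module with a commuting action of
$\Lambda$, and let $\Y_1$ and $\Y_2$ be $\Lambda$-linear intertwining
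operators of types $\binom M{W_1\,\widetilde M}$ and
$\binom{\widetilde M}{W_2\,M}$.  Then
\begin{equation}\label{two}
\Tr^\phi_M\Y_1(\cU(q_z)w_1,q_z)\Y_2(\cU(1)w_2,1)q^{L(0)-c/24}
\end{equation}
converges absolutely for $1<|q_z|<|q|^{-1}$ and extends to a multivalued
holomorphic function of $(z,\tau)$ for $z\notin\Z+\Z\tau$.  Near $z=0$
this function is the convergent series $S(\Y(w_1,z)w_2;\tau)$.  Here $S$
is given by (\ref{one}) with $X=W_1\boxtimes W_2$, and $g$ corresponds
to the product of $\Y_1$ and $\Y_2$ under associativity.
\end{theo}

Part (a) is the one-point case of the modular invariance theorem of
\cite[Section 5]{H3}.  Part (b) is the convergence and genus-one
associativity of \cite{F}.  Every $g$ arises in (b), with
$\widetilde M=W_2\boxtimes M$.

\begin{lemma}\label{dim}
We have $\dim\cT(X)\le\dim\Hom(G,X\boxtimes G)$.  For $S\in\cT(V)$, the
function $S(\one;\tau)$ is a linear combination of functions
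$\tau^l\chi$, where $0\le l<r$ and $\chi$ is the character of a simple
module.
\end{lemma}
\pf The exact functor $M\mapsto M_{[h]}$ is represented by a projective
module $P_h$.  The projective cover of a simple module $W$ occurs in
$P_h$ with multiplicity $\dim W_{[h]}$.  Thus $P_h$ is a summand of a
finite sum of copies of $G$, and $G$ is a summand of a finite sum of
modules $P_h$.  In particular, in the setting of (\ref{one}),
$\Hom(G,M)$ is projective over $\Lambda$.  For
$f\in\Hom(G,X\boxtimes G)$ let $t(f)$ be the pseudo-trace of
$v\mapsto g\circ(1\boxtimes v)\circ f$ on $\Hom(G,M)$.

The map $\pi_h\Y(\cU(1)w,1)q^{L(0)-c/24}$ from $M_{[h]}$ to
$(X\boxtimes M)_{[h]}$ is natural in $M$.  By Yoneda's lemma it is given
by a morphism $P_h\to X\boxtimes P_h$, hence by a matrix with entries in
$\Hom(G,X\boxtimes G)$.  The contribution of $M_{[h]}$ to (\ref{one}) is
the value of $t$ on the sum of the diagonal entries.  So $S$ is the
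image of $t$ under a fixed linear map, which gives the bound.

For $X=V$ and $w=\one$, the morphism is $q^{h-c/24}$ times the
exponential of $2\pi i\tau$ times the nilpotent part of $L(0)$ on $P_h$.
Decomposing $P_h$ gives the second assertion, which is due to Miyamoto
\cite{Mi}.  \epfv

Theorem \ref{span} is dual to the following statement.

\begin{lemma}\label{half}
Let $W$ be simple and let $w\in W_{[h]}$ be nonzero, with
$L(1)w=L(2)w=0$.  Let $m$ be the least value of $\wt w_2+\wt w_3'$ over
all modules $W_2,W_3$, all intertwining operators $\Y_1$ of type
$\binom{W_3}{W\,W_2}$ and all homogeneous vectors with
$\langle w_3',\Y_1(w,1)w_2\rangle\ne0$.  Then $m\le2h/3+\kappa$.
\end{lemma}
\pf Choose $w'\in W'_{[h]}$ with $\langle w',w\rangle\ne0$.  Since $W$
is simple, $w$ and $w'$ are eigenvectors of $L(0)$.  Let $\cF$ be the
space of the functions
\[
F_S(z,\tau)=S(\Y(w,z)w';\tau),\qquad S\in\cT(W\boxtimes W').
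\]
By Lemma \ref{dim}, rigidity and (\ref{r}), $\dim\cF\le r$.  Moreover
$\cF\ne0$: if $S$ is the evaluation $W\boxtimes W'\to V$ followed by the
ordinary trace on $V$, then by (\ref{ev}) the coefficient of $z^{-2h}$
in $F_S$ is a nonzero multiple of the character of $V$.

By (\ref{conj}) and Theorem \ref{modinv}(a), $\cF$ is stable under
\begin{equation}\label{slash}
F(z,\tau)\mapsto j^{-2h}F(z/j,\gamma\tau),\qquad\gamma\in SL_2(\Z).
\end{equation}
It is stable under continuation around $z=0$, since $\Y(\cdot,e^{2\pi
i}z)$ is an intertwining operator.  For the same reason, applied to
$\Y_1$ in (\ref{two}), it is stable under continuation from $z$ to
$z+1$.  By (\ref{slash}) it is then stable under continuation along the
other period.  So $\cF$ is closed under all analytic continuations on
the punctured torus.

Let $k$ be the largest integer such that all elements of $\cF$ vanish to
order at least $k$ at the three half-periods, identically in $\tau$.  At
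$z=0$ they have order at least $-2h-\delta$, by Corollary \ref{square}.
Lemma \ref{wr}, applied to a torus on which $\cF$ is nonzero, with these
four points removed, gives
\begin{equation}\label{k}
3k\le2h+5\delta.
\end{equation}

Now let $\cE$ be the space of the functions
\[
\eta(\tau)^{-2(2h+k)}\,(\partial_z^kF)(-\tau/2,\tau),\qquad F\in\cF,
\]
where $\eta$ is Dedekind's function.  The group $SL_2(\Z)$ permutes the
half-periods transitively, so $\cE\ne0$ by the choice of $k$.  The group
$\Gamma(2)$ fixes them, so $\cE$ is stable under $\tau\mapsto\gamma\tau$
for $\gamma\in\Gamma(2)$, by (\ref{slash}).  Thus $\cE$ is a space of
multivalued functions on the modular curve of level $2$.  This curve is
a sphere with three cusps, and $q^{1/2}$ is a local coordinate at
$\infty$.  By (\ref{slash}), the expansions at the three cusps are those
at $\infty$ of the functions $\eta^{-2(2h+k)}\partial_z^kF$, $F\in\cF$,
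evaluated at
\[
z=-\tau/2,\qquad z=(1-\tau)/2,\qquad z=1/2.
\]
The power of $\eta$ has order $-(2h+k)/6$ in $q^{1/2}$.  We bound the
order of the other factor.

For the first two points we use (\ref{two}), with $w_1=w$ and $w_2=w'$.
By (\ref{conj}) this series is
\[
q^{-c/24}\sum_{a,b}C_{ab}\,(qq_z)^a\,(q_z^{-1})^b,
\]
where $a$ and $b$ are weights of $M$ and $\widetilde M$, and the
$C_{ab}$ are polynomials in $z$ and $\tau$ of bounded degree.  It
converges absolutely as a double series, being the Laurent expansion,
with logarithms, of a function on the product of the punctured unit
discs in $qq_z$ and $q_z^{-1}$.  Since $L(n)w=0$ for all $n>0$, the
vector $\cU(1)w$ is a multiple of $w$.  Hence $C_{ab}=0$ for $a+b<m$.
At the two points in question, $qq_z$ and $q_z^{-1}$ equal
$\pm q^{1/2}$.  So $\partial_z^kF$ is regular of order at least $m-c/12$
in $q^{1/2}$.

For the third point we use the region $0<|z|<1$, ${\rm Im}\,\tau>1$.
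Since $\cF$ is finite dimensional and stable under $\tau\mapsto\tau+1$,
each $F$ has there a Fourier expansion $\sum F_{a,l}(z)q^a\tau^l$.  The
coefficients of its expansion at $z=0$ are functions $S(v;\tau)$, which
involve only exponents $a\ge-\delta-c/24$.  So the other $F_{a,l}$
vanish, and $\partial_z^kF(1/2,\tau)$ is regular of order at least
$-2\delta-c/12$ in $q^{1/2}$.

Lemma \ref{wr} applied to $\cE$ now gives
\[
2\Big(m-\frac c{12}\Big)-2\delta-\frac c{12}-\frac{2h+k}2\le\delta.
\]
Together with (\ref{k}) this yields
$m\le2h/3+c/8+23\delta/12\le2h/3+\kappa$.  \epfv

{\it Proof of Theorem \ref{span}}\hspace{2ex} Suppose first that $W$ is
simple and that a nonzero $w\in W'_{[h]}$ annihilates all the listed
vectors.  Then $L(1)w=L(2)w=0$.  Apply Lemma \ref{half} to $w$, and then
(\ref{sym1}) and (\ref{sym2}).  We obtain an intertwining operator
$\Y_1$ with values in $W$ and homogeneous vectors $a,b$ satisfying
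(\ref{light}) such that $\langle w,\Y_1(a,1)b\rangle\ne0$.  Every module
is a quotient of a finite sum of copies of $G$, so we may take
$a,b\in G$.  This contradicts the choice of $w$.

The general case follows by induction on the length of $W$.  Indeed, the
listed vectors of a quotient of $W$ lift to listed vectors of $W$,
because $G\boxtimes G$ is projective.  \epfv

{\it Proof of Theorem \ref{holo}(a)}\hspace{2ex} Here $G=V$ and
$\kappa=c/8$.  If $h>3c/8$, then (\ref{light}) gives $\wt a+\wt b<h$.
So $V_{(h)}$ is spanned by $C_2(V)\cap V_{(h)}$ and $L(-2)V_{(h-2)}$.
Since $3c/8\ge2$, the algebra $V/C_2(V)$ is generated in weights at most
$3c/8$.  This implies strong generation in those weights \cite{KL}.
\epf

\begin{rema}{\rm
Genus-one two-point functions were used by Moore and Seiberg \cite{MS}
and by Huang \cite{H1} to derive the Verlinde formula from their
monodromy.  In Lemma \ref{half} we use their orders of vanishing, and
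all that we need to know about the monodromy is a bound for its rank.}
\end{rema}

\section{Growth of weight spaces and the finiteness of the set of
characters}

In this section we prove Theorem \ref{main}(a).  We shall see that
modular invariance bounds the dimension of each weight space by a fixed
power of the dimensions in low weights, up to a factor depending only on
the weight.  Corollary \ref{square} produces arbitrarily high powers of
these dimensions.  Both can hold only if the dimensions in low weights
are bounded.

Let $\cE_V=\{S(\one;\tau)\mid S\in\cT(V)\}$.  This space contains the
characters of all modules, has dimension at most $r$, and is stable
under $SL_2(\Z)$.

\begin{lemma}\label{zero}
There is a number $N_1$, depending only on the genus, with the following
property.  If $V$ and $\widetilde V$ lie in the genus, a nonzero linear
combination of characters of $V$-modules and $\widetilde V$-modules has
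a nonzero coefficient of $q^{h-c/24}$ for some $h\le N_1$.
\end{lemma}
\pf Apply Lemma \ref{wr} to $\cE_V+\cE_{\widetilde V}$ on the modular
curve of level $2$, with $\rho=2r$ and $e_p=-2\delta-c/12$ at each cusp.
This bounds $A$.  \epfv

\begin{propo}\label{bounded}
Let $N=\max(N_0,N_1)$.  Then $\dim G_{[\le N]}$ is bounded on the genus.
\end{propo}

The proof uses the following lemma, a version in residue characteristic
zero of the bounds of Dwork and Robba \cite{DR}.

\begin{lemma}\label{dwork}
Let $K$ be a field with a nonarchimedean absolute value that takes all
positive real values and is trivial on $\Q$.  Let $f_1,\dots,f_\rho$ be
linearly independent formal series $\sum a_{n,l}q^n\ell^l$ over $K$,
with $n\in\frac1e\Z$ bounded below and $0\le l<r$.  Suppose that
$|a_{n,l}|\epsilon^n\to0$ as $n\to\infty$ for every $\epsilon\in(0,1)$.
If their Wronskian for the derivation $q\partial_q+\partial_\ell$ has
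bounded coefficients, then so does each $f_i$.
\end{lemma}
\pf Write the Wronskian as $\sum b_{n,l}q^n\ell^l$.  Consider the matrix
of coefficients of the $f_i$, with columns indexed by the pairs $(n,l)$.
For a $\rho\times\rho$ minor $\mu$, let $n(\mu)$ be the sum of the
indices $n$ of its columns.  We claim that for $\epsilon\in(0,1)$,
\begin{equation}\label{minor}
\max_\mu|\mu|\,\epsilon^{n(\mu)}=\max_{n,l}|b_{n,l}|\,\epsilon^n.
\end{equation}
Multiplying $q^{1/e}$ by an element of $K$ commutes with the derivation.
So it suffices to prove (\ref{minor}) for $\epsilon=1$ and for series
whose coefficients tend to $0$.  A change of basis multiplies both sides
by the same factor.  We may therefore assume that a minor of maximal
absolute value is that of an identity submatrix.  By Cramer's rule all
coefficients then have absolute value at most $1$.  The reductions of
the $f_i$ are finite sums and are linearly independent over the residue
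field, which has characteristic zero.  Their Wronskian is therefore
nonzero, and both sides of (\ref{minor}) equal $1$.

Letting $\epsilon\to1$ in (\ref{minor}) shows that the minors are
bounded.  One of them is nonzero, so Cramer's rule bounds the
coefficients.  \epfv

{\it Proof of Proposition \ref{bounded}}\hspace{2ex} For a sequence of
algebras $V_j$ in the genus, put $d_j(h)=1+\dim G_{[\le h]}$, and
suppose that $D_j=d_j(N)\to\infty$.  Fix a nonprincipal ultrafilter on
the indices $j$; limits and the words ``almost all'' refer to it.  Put
\[
\lambda(h)=\lim_j\frac{\log d_j(h)}{\log D_j}\in[0,\infty].
\]
This function is nondecreasing, and $\lambda(N)=1$.  By Corollary
\ref{square}, $\lambda(4h+3\delta)\ge2\lambda(h)$, so $\lambda$ is
unbounded.  We shall show that it is bounded.

If $h>N$, the weights in (\ref{light}) are less than $h$, since each is
at most $2h/3+\kappa+\delta$.  Theorem \ref{span} gives
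\[
\lambda(h)\le\max\Big(\lambda(h-1/e),\ \max_{a+b\le2h/3+\kappa}
\big(\lambda(a)+\lambda(b)\big)\Big),
\]
where $a,b\ge-\delta$.  So $\lambda$ is finite.  Since $x^{2/3}$ is
concave and $2\cdot3^{-2/3}<1$, induction gives
\begin{equation}\label{sub}
\lambda(h)\le B(h+\delta+1)^{2/3}
\end{equation}
for a sufficiently large $B$.

Consider the complex sequences $x=(x_j)$ that are bounded by a power of
$D_j$ for almost all $j$, and put
$|x|=\exp(\lim_j\log|x_j|/\log D_j)$.  Modulo the sequences with
$|x|=0$ they form a field $K$ as in Lemma \ref{dwork}, and the absolute
value is trivial on $\C\subset K$.

For each $j$, extend the character $\chi_1$ of $G$ by characters of
simple modules to a basis $\chi_1,\dots,\chi_p$ of the span of all
characters.  The number $p$ is the same for almost all $j$.  The
coefficients of each $\chi_i$ are bounded by those of $\chi_1$.  So by
(\ref{sub}) we obtain series $\chi_i$ over $K$ satisfying the decay
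condition of Lemma \ref{dwork}.  They are linearly independent over $K$.
Indeed, by Lemma \ref{zero}, one of the finitely many $p\times p$ minors
formed from their coefficients in weights at most $N$ is a nonzero
integer for almost all $j$.

Put $\ell=2\pi i\tau$.  By Lemma \ref{dim}, $\cE_{V_j}$ lies in the
space with basis $\{\ell^l\chi_i\}$.  Declare this basis orthonormal and
choose an orthonormal basis of $\cE_{V_j}$.  Its size $\rho$ is the same
for almost all $j$.  Its coordinates have modulus at most $1$, and one
of its maximal minors is bounded away from $0$ for almost all $j$.  We
thus obtain linearly independent series $f_1,\dots,f_\rho$ over $K$,
satisfying the decay condition, whose span contains $\chi_1$.

The Wronskian of a basis of $\cE_{V_j}$ is a modular form of weight
$\rho(\rho-1)$ for one of the twelve characters of $SL_2(\Z)$.  It is
holomorphic on the upper half plane and has order at least
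$-\rho(\delta+c/24)$ in $q$.  These forms span a finite-dimensional
space independent of $j$.  Hence all coefficients of the Wronskian of
the $f_i$ are $\C$-linear combinations of finitely many of them, and so
they are bounded in $K$.  By Lemma \ref{dwork} the coefficients of
$\chi_1$ are bounded in $K$.  This says that $\lambda$ is bounded, a
contradiction.  \epfv

{\it Proof of Theorem \ref{main}(a)}\hspace{2ex} A simple module is a
quotient of $G$.  By Proposition \ref{bounded} there are finitely many
possibilities for the dimensions of its weight spaces of weight at most
$N$.  By Lemma \ref{zero} these dimensions determine its character.
\epf

\section{Dependence on finitely many structure constants, and the
construction of the families}

In this section we prove the remaining assertions.  Theorem \ref{span}
expresses vectors of $V$ through vectors of other modules, so in general
it does not directly give generators of $V$.  We shall use it instead to
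place all the algebras of a genus in one Noetherian space.

By Theorem \ref{main}(a) we may fix the character of each simple object
of $\cC$.  Let $\Omega$ be the set of isomorphism classes of the
following data: an algebra $V$ in the genus, a ribbon equivalence giving
these characters, an isomorphism $G\cong G'$ of $V$-modules, and a
homogeneous basis of $G_{[\le N_0]}$.  We write $V_\sigma$ for the
algebra belonging to $\sigma\in\Omega$, and $(\cdot,\cdot)$ for the
resulting nondegenerate form on $G$.  The {\em structure maps} are this
form, the operators $L(n)$, the elements of $\End_\cC G$, and the
products
\[
\pi_h\Y_f(\cdot,1)\,\cdot\ :\ G_{[a]}\otimes G_{[b]}\to G_{[h]},
\qquad f\in\Hom_\cC(G\boxtimes G,G).
\]
Through the isomorphism $G\cong G'$, the correspondences
$\Y_1\mapsto\Y_2$ and $\Y_1\mapsto\Y_3$ of (\ref{sym1}) and (\ref{sym2})
become two linear operators on $\Hom_\cC(G\boxtimes G,G)$.

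Fix bases of the morphism spaces of $\cC$.  The {\em coordinates} of
$\sigma$ are the matrix entries of these two operators and of the
structure maps among weights at most $N_0$.  They define a map from
$\Omega$ to a finite-dimensional affine space.  We give $\Omega$ the
inverse image of the Zariski topology, which is Noetherian.  A function
on an open subset of $\Omega$ is {\em regular} if it is locally a
quotient of polynomials in the coordinates, with nonvanishing
denominator.  Vector bundles on $\Omega$ are understood with respect to
this sheaf of functions.

\begin{propo}\label{bundle}
For each $h$, the spaces $G_{[h]}$ form a vector bundle on $\Omega$, in
such a way that all structure maps are regular.
\end{propo}
\pf For $h\le N_0$ we use the chosen bases.  Let $h>N_0$, and assume the
assertion for the weights less than $h$ and the structure maps among
them.  We work locally on $\Omega$.  Call a regular section of weight
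less than $h$ {\em light}.  Call a section of $G_{[h]}$ {\em elementary}
if it has one of the forms
\[
L(-n)w\quad(n=1,2),\qquad\pi_h\Y_g(a,1)b,
\]
where $w,a,b$ are light and $a,b$ satisfy (\ref{light}).  Call a linear
combination of elementary sections with regular coefficients {\em
heavy}.  Since
\begin{equation}\label{gap}
\frac{2h}3+\kappa+\delta<h,
\end{equation}
Theorem \ref{span} shows that the elementary sections span each fiber.

We shall use the Virasoro relations and the commutator formula
\begin{equation}\label{comm}
[L(n),\Y_f(w,x)]=x^{n+1}\frac d{dx}\Y_f(w,x)
+\sum_{i\ge1}\binom{n+1}ix^{n+1-i}\Y_f(L(i-1)w,x).
\end{equation}
Together with (\ref{conj}), they show that $L(n)$ sends heavy sections
to light ones for $n>0$.  The elements of $\End_\cC G$ clearly preserve
heavy sections.  So does $L(0)$, because its nilpotent part is
determined by the twist and is therefore a fixed element of
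$\End_\cC G$.

We claim that the function
\begin{equation}\label{three}
(w_3,\Y_f(w_1,1)w_2)
\end{equation}
is regular whenever each $w_i$ is light or heavy.  We use induction on
the number $p$ of heavy sections; the case $p=0$ holds by assumption.
If $p>0$, then by (\ref{sym1}), (\ref{sym2}) and the preceding paragraph
we may assume that $w_2$ is elementary.

If $w_2=L(-n)w$, we move $L(-n)$ to the left using (\ref{comm}) and
express the derivative by (\ref{conj}).  This writes (\ref{three}) in
terms of similar functions with fewer heavy sections.

Suppose that $w_2=\pi_h\Y_g(a,1)b$.  Then (\ref{three}) is a coefficient
of the expansion at $x=0$ of
\[
(w_3,\Y_f(w_1,1)\Y_g(a,x)b).
\]
This is a component of the four-point function $\Phi\in\mathfrak F$ of
the vectors $w_1,a,b,w_3$.  By (\ref{gap}), the sum of their weights
plus $\delta$ is less than $3h$.  Consider the subspace of $\mathfrak F$
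of functions with orders at least (\ref{orders}) for $s=t=u=-\delta$.
By Proposition \ref{four}, an element of this subspace is determined by
its finitely many coefficients at $0,1,\infty$ with exponents less than
(\ref{orders}) for $s=t=u=h$.  This subspace does not depend on
$\sigma$.  Hence (\ref{three}) is a linear combination, with constant
coefficients, of coefficients of $\Phi$ that involve only intermediate
weights less than $h$.

It remains to see that these coefficients are regular.  Write
$G\boxtimes G$ as a summand of $G^{\oplus r}$, so that the intermediate
vectors in (\ref{s}) and (\ref{tu}) lie in $G$.  Only $p-1$ of the
sections $w_1,a,b,w_3$ are heavy.  By the induction on $p$ and
(\ref{conj}), an intermediate vector of weight less than $h$ has regular
pairings with all light sections, and so it is light.  By the induction
on $p$ again, the remaining matrix coefficient is regular.  This proves
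the claim.

The pairing of a heavy section $w_3$ with an elementary section either
is of the form (\ref{three}) or equals $(L(n)w_3,w)$.  So it is regular.
Choose elementary sections forming a basis at a point $\sigma$.  Their
Gram determinant is regular and nonzero near $\sigma$, and
$\dim G_{[h]}$ is constant, so they form a basis near $\sigma$.  A
section has regular coefficients in this basis if and only if its
pairings with all heavy sections are regular.  These bases therefore
define a vector bundle, whose regular sections are locally the heavy
ones.  By what we have proved, all structure maps among weights at most
$h$ are regular.  \epfv

\begin{corol}\label{vbundle}
The spaces $(V_\sigma)_{(n)}$ form vector bundles on $\Omega$.  All
products $u_kv$, the vacuum and the conformal vector are regular.
\end{corol}
\pf Choose a presentation $G^{\oplus p}\to G\stackrel{\epsilon}{\to}V\to0$
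of the unit object of $\cC$.  In each weight the first map is regular
and of constant rank, so its cokernel is a vector bundle.  Since
$G\boxtimes G$ is projective, $\epsilon\boxtimes\epsilon$ lifts to a
morphism $f:G\boxtimes G\to G$ in $\cC$.  Then
$Y(\epsilon a,x)\epsilon b=\epsilon\Y_f(a,x)b$, so the products are
regular.  Finally, $\one$ is the unit of the one-dimensional algebra
$V_{(0)}$, and $\omega=L(-2)\one$.  \epfv

{\it Proof of Theorem \ref{holo}(b)}\hspace{2ex} The character of a
holomorphic algebra, multiplied by $\eta^c$, is a modular form of weight
$c/2$ \cite{Z}.  So it is determined by the dimensions in weights at
most $c/24$.  Two algebras with the same data in weights at most
$N_0=3c/8$ therefore give points of the same space $\Omega$.  These
points have the same coordinates, since in those weights the operators
$L(n)$ and the invariant form are determined by $\omega$ and the
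products.  They lie in the same open sets, and every regular function
takes the same value at both.  By Corollary \ref{vbundle} the two
algebras have bases with the same structure constants.  \epfv

{\it Proof of Theorem \ref{main}(b) and (c)}\hspace{2ex} Let $\Omega'$
be an irreducible closed subset of $\Omega$.  We shall find a family
that contains the algebras $V_\sigma$ for all $\sigma$ in a nonempty
open subset of $\Omega'$, and on which the codimension of $C_2$ is
bounded.  The theorem then follows by Noetherian induction.

Let $\overline S$ be the Zariski closure of the set of coordinates of
points of $\Omega'$, and let $K$ be its function field.  By Corollary
\ref{vbundle}, the generic fibers of the weight spaces form a vertex
operator algebra $V_K$ over $K$.  Choose one point of $\Omega'$ and an
integer $n_0\ge2$ such that, at this point, $C_2$ contains all vectors
of weight greater than $n_0$.  In each weight, ranks can only drop under
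specialization.  So $V_K$ has the same property, and its invariant form
is nondegenerate.

The algebraic closure of $K$ is isomorphic to $\C$, so Theorem
\ref{known}(b) applies to $V_K$ after extension of scalars.  The Zhu
algebra $V_K/O(V_K)$ is finite dimensional, and the eigenvalues of the
class of $\omega$ are lowest weights of simple modules \cite{Z}.  They
are therefore rational.  So there is a nonzero $P\in\Q[t]$ such that
\begin{equation}\label{zhu}
P(\omega)\in O(V_K),
\end{equation}
where powers are taken for Zhu's product.  In any vertex operator
algebra satisfying such a relation, the lowest weight of a nonzero
module is a root of $P$.

Choose $n_1\ge2n_0$ larger than the real roots of $P$ and larger than
all weights occurring in one expression of the relation (\ref{zhu}).
Choose bases of the spaces $(V_K)_{(n)}$, $n\le n_1$, including $\one$
and $\omega$ (if nonzero).  There is a smooth affine open subset
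$S\subset\overline S$, with coordinate ring $R$, such that:
\begin{itemize}
\item these bases are regular and remain bases at all points of
$\Omega'$ lying over $S$;
\item their structure constants lie in $R$, and their Gram determinants
are units of $R$;
\item (\ref{zhu}) holds over $R$, and each basis vector of weight
greater than $n_0$ is an $R$-linear combination of products $u_{-2}v$ of
basis vectors.
\end{itemize}
Let $\cV\subset V_K$ be the $R$-span of the normally ordered monomials
in the basis vectors of weight at most $n_0$ and their derivatives.  The
singular parts of the operator products of these generators have weight
less than $2n_0$.  By the usual reordering argument \cite{KL}, $\cV$ is
a vertex operator algebra over $R$, and in weights at most $n_1$ it is
free on the chosen bases.  Its weight spaces are finitely generated and
span those of $V_K$.

Let $\cV_s$ be the fiber at any $s\in S$.  The algebra
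$\cV_s/C_2(\cV_s)$ is generated in weights at most $n_0$ and vanishes in
the weights $n_0<n\le2n_0$.  So it vanishes in all weights greater than
$n_0$, and its dimension is bounded.  The radical of the invariant form
on $\cV_s$ is a module with no vectors of weight at most $n_1$.  By
(\ref{zhu}) it is zero.  Hence $\cV_s$ is strongly finite.

It follows that $\dim(\cV_s)_{(n)}$ is the rank at $s$ of the Gram
matrix of the monomials of weight $n$, and so it is at most
$\dim_K(V_K)_{(n)}$.  The reverse inequality holds by Nakayama's lemma.
A finitely generated module of constant fiber dimension over $R$ is
projective.  Thus $\cV$ is a family.

Finally, let $\sigma\in\Omega'$ lie over $s\in S$.  Evaluating regular
sections at $\sigma$ gives a homomorphism $\cV_s\to V_\sigma$.  It is
injective because $\cV_s$ is simple, and the two algebras have the same
graded dimension as $V_K$.  So it is an isomorphism.  \epf

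\begin{rema}{\rm
The use of a relation in the Zhu algebra to exclude modules of large
lowest weight follows the proof of Dong and Zhang \cite{DZ} that
rational vertex operator algebras are finitely generated.}
\end{rema}

A {\em first-order deformation} of $V$ is a vertex operator algebra over
$\C[t]/(t^2)$, with free weight spaces and central charge $c$, that
reduces to $V$ modulo $t$.

\begin{corol}\label{rigid}
Up to isomorphism, a genus contains only finitely many algebras all of
whose first-order deformations are trivial.  In particular, H\"ohn's
conjecture holds for every genus in which no algebra has a nontrivial
first-order deformation.
\end{corol}
\pf Let $\cV$ be one of the finitely many families constructed above,
with base $S$.  Its fibers are simple and strongly generated in weights
at most $n_0$.  So they are determined by $\omega$ and the products in
weights at most $2n_0$.  These data give a morphism $\psi$ from $S$ to
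an affine space, and two fibers are isomorphic exactly when their images
lie in one orbit of the group of graded changes of basis.

Suppose that all first-order deformations of $\cV_s$ are trivial.  By
induction on the order, the restriction of $\cV$ to any formal arc
through $s$ is trivial.  So $\psi$ maps all these arcs into the orbit of
$\psi(s)$.  As $S$ is smooth and connected, $\psi(S)$ lies in the
closure of this orbit.  An orbit is open in its closure, so all fibers
over some open neighborhood of $s$ are isomorphic to $\cV_s$.  Any two
nonempty open subsets of $S$ meet.  Hence $\cV$ contains at most one
such algebra, up to isomorphism.  \epf

\begin{thebibliography}{BNRW}

\bibitem[BNRW]{BNRW} P. Bruillard, S.-H. Ng, E. Rowell and Z. Wang,
Rank-finiteness for modular categories, {\em J. Amer. Math. Soc.} {\bf
29} (2016), 857--881.

\bibitem[DM1]{DM1} C. Dong and G. Mason, On quantum Galois theory, {\em
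Duke Math. J.} {\bf 86} (1997), 305--321.

\bibitem[DM2]{DM2} C. Dong and G. Mason, Holomorphic vertex operator
algebras of small central charge, {\em Pacific J. Math.} {\bf 213}
(2004), 253--266.

\bibitem[DZ]{DZ} C. Dong and W. Zhang, Rational vertex operator algebras
are finitely generated, {\em J. Algebra} {\bf 320} (2008), 2610--2614.

\bibitem[DR]{DR} B. Dwork and P. Robba, Effective $p$-adic bounds for
solutions of homogeneous linear differential equations, {\em Trans.
Amer. Math. Soc.} {\bf 259} (1980), 559--577.

\bibitem[EMS]{EMS} J. van Ekeren, S. M\"oller and N. Scheithauer,
Construction and classification of holomorphic vertex operator algebras,
{\em J. Reine Angew. Math.} {\bf 759} (2020), 61--99.

\bibitem[EGNO]{EGNO} P. Etingof, S. Gelaki, D. Nikshych and V. Ostrik,
{\em Tensor Categories}, Math. Surveys and Monographs, Vol. 205, Amer.
Math. Soc., 2015.

\bibitem[F]{F} F. Fiordalisi, Logarithmic intertwining operators and
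genus-one correlation functions, {\em Commun. Contemp. Math.} {\bf 18}
(2016); arXiv:1602.03250.

\bibitem[Ho]{Ho} G. H\"ohn, Genera of vertex operator algebras and
three-dimensional topological quantum field theories, in: {\em Vertex
Operator Algebras in Mathematics and Physics}, Fields Inst. Commun.,
Vol. 39, Amer. Math. Soc., 2003, 89--107.

\bibitem[H1]{H1} Y.-Z. Huang, Vertex operator algebras and the Verlinde
conjecture, {\em Commun. Contemp. Math.} {\bf 10} (2008), 103--154.

\bibitem[H2]{H2} Y.-Z. Huang, Cofiniteness conditions, projective covers
and the logarithmic tensor product theory, {\em J. Pure Appl. Algebra}
{\bf 213} (2009), 458--475.

\bibitem[H3]{H3} Y.-Z. Huang, Modular invariance of (logarithmic)
intertwining operators, {\em Comm. Math. Phys.} {\bf 405} (2024);
arXiv:2305.15152.

\bibitem[HLZ]{HLZ} Y.-Z. Huang, J. Lepowsky and L. Zhang, Logarithmic
tensor category theory, Parts I--VIII; Part VIII is arXiv:1110.1931.

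\bibitem[HLZ2]{HLZ2} Y.-Z. Huang, J. Lepowsky and L. Zhang, Logarithmic
tensor category theory, II: Logarithmic formal calculus and properties
of logarithmic intertwining operators, arXiv:1012.4196.

\bibitem[KL]{KL} M. Karel and H. Li, Certain generating subspaces for
vertex operator algebras, {\em J. Algebra} {\bf 217} (1999), 393--421.

\bibitem[MMS]{MMS} S. Mathur, S. Mukhi and A. Sen, On the classification
of rational conformal field theories, {\em Phys. Lett. B} {\bf 213}
(1988), 303--308.

\bibitem[Mc]{Mc} R. McRae, Rigidity for pivotal braided r-categories of
moderate growth and applications to vertex operator algebras,
arXiv:2611.17732.

\bibitem[Mi]{Mi} M. Miyamoto, Modular invariance of vertex operator
algebras satisfying $C_2$-cofiniteness, {\em Duke Math. J.} {\bf 122}
(2004), 51--91.

\bibitem[MS]{MS} G. Moore and N. Seiberg, Classical and quantum
conformal field theory, {\em Comm. Math. Phys.} {\bf 123} (1989),
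177--254.

\bibitem[S]{S} A. N. Schellekens, Meromorphic $c=24$ conformal field
theories, {\em Comm. Math. Phys.} {\bf 153} (1993), 159--185.

\bibitem[Z]{Z} Y. Zhu, Modular invariance of characters of vertex
operator algebras, {\em J. Amer. Math. Soc.} {\bf 9} (1996), 237--302.

\end{thebibliography}

\end{document}
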